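# Beating 3.59 for minimum latency, with any fixed number of depots

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In the *minimum latency problem* we are given a finite metric $c$, a set $V$ of $n$ clients, and $k$ unit-speed vehicles at depots $r_1,\dots,r_k$, not necessarily distinct. The latency of a client is the first time a vehicle reaches it. The goal is to minimize the sum of the latencies. The case $k=1$ is the classical *traveling repairman problem*.

**Previous results.** For $k=1$, Blum et al. [4] gave the first constant ratio. It was improved to 21.55 by Goemans and Kleinberg [9] and to 7.18 by Archer, Levin and Williamson [2]. In 2003, Chaudhuri, Godfrey, Rao and Talwar [5] obtained
$$\min_{\gamma>1}\frac{\gamma+1}{\ln\gamma}=3.591\ldots$$
To my knowledge this has remained the best ratio for general metrics (see [10] for a recent account). Better ratios are known for special metrics, such as trees and the Euclidean plane [1, 14].

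For several vehicles, Post and Swamy [13] obtained 7.183 with a common depot and 8.497 with arbitrary depots. Their results allow $k$ to be part of the input. I know of no better bounds for any fixed $k\ge2$.

**New results.**

**Theorem 1.** For every fixed $k\ge1$ and $\varepsilon>0$, minimum latency in general metrics, with $k$ vehicles and arbitrary depots, has a deterministic polynomial-time approximation algorithm with ratio
$$\frac{23}{6\ln3}+\varepsilon<3.4893+\varepsilon .$$

One of the tools also settles *min-max multiple TSP* for fixed $k$, relative to TSP. In that problem each vehicle has a prescribed start and end, every point must be visited, and the longest route is to be minimized. Given an $\alpha$-approximation for metric TSP, the best previous ratio I know of is $\alpha+1-1/k$ for closed tours from a common depot, due to Frederickson, Hecht and Kim [8].

**Theorem 2.** If metric TSP has a polynomial-time $\alpha$-approximation, then min-max multiple TSP has a polynomial-time $(\alpha+\varepsilon)$-approximation for every fixed $k$ and $\varepsilon>0$.

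By [11], this gives a ratio below $3/2$. In both theorems the exponent of the running time depends on $k$ and $\varepsilon$.

**Ideas and credit.** Section 4 has a parallel in the heavy/light principle of Deppert, Kaul and Mnich [7] for multi-depot TSP: only heavy connections need to be guessed, because light ones can be paid for twice. We separate heavy from light regions recursively. In a region whose connecting tree is light, every vehicle buys its own copy of the tree, and work can then be moved freely between vehicles. The recursion over laminar cuts follows Traub, Vygen and Zenklusen [16]; see also [15] and Li [12], who splits along uncrossed cuts as we do. Those works bound total length, whereas we need a bound for each vehicle. For $k=1$, a result of [5] can replace Section 4.

Going below 3.59 needs a second idea, given in Section 3. Earlier algorithms cover geometrically growing *prefixes* of the optimal route, each in a random direction [9, 5]. We guess intermediate depots and let every other phase omit the beginning of its prefix. All phases are sampled independently from one common fractional schedule, in the spirit of the configuration LPs of [13]. An omission hurts only clients whose fractional visiting time is widely spread. These are exactly the clients that gain from independent sampling, and Lemma 7 shows that the gain pays for the loss. Occasional restarts, an idea of Sitters [14], keep the guessing polynomial.

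## 2. Covering tools

Metrics may have zero distances. For point weights $\pi$, the weight of a subgraph is the total weight of its distinct points.

We use the following theorem of [5], which also underlies the orienteering algorithm of [6].

**Fact.** For fixed $\delta>0$ there is a polynomial-time algorithm that, given a metric, points $s,t$ and an integer $Q$, finds a tree containing $s$, $t$ and at least $Q$ points. Its cost is at most $1+\delta$ times the length of a shortest $s$–$t$ walk visiting at least $Q$ points.

**Corollary 3.** Given nonnegative integer weights $\pi$ in unary, a point $z$ and a bound $\Lambda$, one can find in polynomial time a tree containing $z$, of cost at most $(1+\delta)\Lambda$, that weighs at least as much as every walk from $z$ of length at most $\Lambda$.

*Proof.* If there are $N$ points, replace each point $v$ by $(N+1)\pi(v)+1$ copies. A tree with at least as many copies as a given walk then has at least its weight. Try all $t$ and $Q$, and keep the heaviest tree within the cost bound. ∎

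Section 4 proves the following version for $k$ vehicles.

**Lemma 4.** Fix $k$ and $\delta>0$. The input is a metric on a set $W$, nonnegative integer weights in unary, a bound $L>0$, and points $z_i,z_i'$ for $i=1,\dots,k$. Call walks $P_1,\dots,P_k$ *admissible* if each $P_i$ has length at most $L$ and passes through $z_i$ and $z_i'$. If admissible walks exist, one can find in polynomial time trees $T_i\ni z_i,z_i'$, each of cost at most $(1+\delta)L$, such that
$$\pi\Big(\bigcup_iT_i\Big)\ge\pi\Big(\bigcup_iP_i\Big)\quad\text{for all admissible }P_1,\dots,P_k .$$

For $k=1$ this follows from Corollary 3: try every starting point, and add more than $\pi(W)$ to the weights of $z_1$ and $z_1'$.

## 3. Proof of Theorem 1

### 3.1 Setup

Fix an optimal solution, in which each vehicle rests after finishing its route. Let $U(t)$ be the number of clients with latency greater than $t$, so that $\mathrm{OPT}=\int_0^\infty U(t)\,dt$. Let
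$$D=\max_{v\in V}\min_i c(r_i,v)\le \mathrm{OPT}.$$
We may assume $D>0$. Fix an integer $K\ge5$ and put
$$\delta=\frac1K,\qquad \tau_0=\frac{\delta D}{3^{K+1}n},\qquad \theta=\frac{\delta}{6K3^Kn^2}.$$

The algorithm tries every multiple $\tau$ of $\delta\tau_0$ in $[\tau_0,3^K\tau_0]$ and returns the best solution found. Given $\tau$, let $t_j=3^j\tau$. Let $J$ be the least positive multiple of $K$ with $t_J\ge nD$. Then $J=O(\log n)$ and
$$nt_1\le\delta D,\qquad t_J\le3^KnD. \tag{1}$$

Take the complete graph on the clients and depots. Subdivide every edge at distances $t_0,\dots,t_J$ from each end, whenever these points lie on the edge. Let $W$ be the resulting point set with the shortest-path metric. Original distances are unchanged, so routes in $W$ can be shortcut to routes in the original instance.

**Observation.** For $1\le j\le J$, each optimal vehicle is at a point of $W$ at some time in $[t_{j-1},t_j]$.

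Indeed, suppose it is inside an original edge at time $t_{j-1}$, having entered that edge at time $\sigma\le t_{j-1}$. Either it finishes the edge by time $\sigma+t_{j-1}\in[t_{j-1},t_j]$, or it is at a subdivision point at that time.

### 3.2 From trees to routes

A *plan* has phases $j=1,\dots,J+1$. Phase $j$ has a budget $\ell_j$. For each vehicle $i$ it has an *anchor* $z_{i,j}\in W$ and a tree $T_{i,j}\ni z_{i,j-1},z_{i,j}$ of cost at most $(1+\delta)\ell_j$. Here $z_{i,0}=r_i$. Let $N_j$ be the number of clients in no tree of phases $1,\dots,j$. We require $N_{J+1}=0$.

**Lemma 5.** A plan can be turned in polynomial time into routes of total latency at most
$$(1+\delta)\Big(n\ell_1+\sum_{j=1}^J(\ell_j+\ell_{j+1})N_j\Big).$$

*Proof.* Consider a tree $T$ with anchors $z,z'$. Let $Q$ be the tree path from $z$ to $z'$. Let $P$ be a walk from $z$ to $z'$ that uses the edges of $Q$ once and all other edges of $T$ twice. Then $c(P)+c(Q)=2c(T)$.

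Toss a fair coin to choose one of two walks from $z$ to $z'$:

- follow $P$;
- follow $Q$, then $P$ backwards, then $Q$ again.

The expected length is $2c(T)$. A point at position $p$ on $P$ is reached by time $p$ in the first walk and by time $c(Q)+c(P)-p$ in the second. The average is $c(T)$.

Concatenate these walks for each vehicle. A client first covered in phase $j$ has expected latency at most $(1+\delta)\big(2\sum_{h<j}\ell_h+\ell_j\big)$. Summing over clients gives $(1+\delta)\sum_j\ell_j(N_{j-1}+N_j)$, which is the stated bound.

To derandomize, assign each client to one tree of its first phase. The resulting bound on the total latency is a sum of terms that each depend on one coin, so the coins can be optimized separately. ∎

For phase $J+1$, take $\ell_{J+1}=t_{J+1}$, use the depots as anchors, and join every client to its nearest depot. This costs at most $nD\le t_{J+1}$.

Divide phases $1,\dots,J$ into *epochs* of $K$ consecutive phases. Each epoch begins and ends at the depots and is constructed separately.

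### 3.3 A fractional schedule for one epoch

In Sections 3.3–3.5, renumber the phases of the epoch as $1,\dots,K$ and shift the indices of the times accordingly. Thus $t_j=3^jt_0$ for all integers $j$, and $z_{i,0}=z_{i,K}=r_i$.

A *window* is a pair $(a,j)$ of one of two kinds:

- $a=0$ and $1\le j\le K$. Its time interval is $[0,t_j]$.
- $a\in\{j-2,j-3\}$, $a\ge1$ and $j<K$. Its time interval is $[t_a,t_j]$.

Let $\ell(a,j)$ be the length of the interval. Given anchors, a *cover* for $(a,j)$ consists of $k$ trees $T_i\ni z_{i,j-1},z_{i,j}$, each of cost at most $(1+\delta)\ell(a,j)$. Set
$$\omega_j=\begin{cases}23/6+2&\text{if }j\in\{1,2,K-2,K-1\},\\ 23/6&\text{otherwise.}\end{cases}$$

**Lemma 6.** In polynomial time one can find anchors, numbers $0=y_{v,0}\le y_{v,1}\le\dots\le y_{v,K}\le1$ for each client $v$, and a distribution on polynomially many covers for each window, such that
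$$\Pr[\text{the cover for }(a,j)\text{ contains }v]\ge y_{v,j}-y_{v,a}-\theta \tag{2}$$
for all clients and windows, and
$$\sum_{j=1}^K\omega_jt_j\sum_v(1-y_{v,j})\le\sum_{j=1}^K\omega_jt_jU(t_j). \tag{3}$$

*Proof.* Enumerate the anchors $z_{i,j}$ for $1\le j<K$, and integers $0\le u_K\le\dots\le u_1\le n$. Call a guess *correct* if $u_j=U(t_j)$ for all $j$, and optimal vehicle $i$ is at $z_{i,j}$ at some time in $[t_{j-1},t_j]$ for all $i$ and $1\le j<K$. A correct guess exists by the Observation.

Let $\mathcal Y$ be the polytope of monotone vectors $y$ as in the statement that satisfy $\sum_v(1-y_{v,j})=u_j$ for $1\le j\le K$. For a window $I=(a,j)$, write $y_v(I)=y_{v,j}-y_{v,a}$.

Assume the guess is correct. Then $\mathcal Y$ contains the vector $y^*$ in which, for $j\ge1$, the entry $y^*_{v,j}$ indicates that $v$ has optimal latency at most $t_j$.

During the interval of $I=(a,j)$, optimal vehicle $i$ passes both $z_{i,j-1}$ and $z_{i,j}$. For $a\ge1$ this holds because $a\le j-2$ and $j<K$. For $a=0$ it holds because the interval starts at time 0, when the vehicle is at its depot. So the optimal vehicles trace admissible walks for $L=\ell(I)$, and these walks visit every $v$ with $y^*_v(I)=1$.

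Let $p$ be any probability vector on the at most $3Kn$ pairs $(I,v)$. For each $I$, apply Lemma 4 with client weights $\lfloor p_{I,v}\cdot 6Kn/\theta\rfloor$ and weight zero elsewhere, obtaining a cover $C_I$. Also compute $y\in\mathcal Y$ minimizing $\sum p_{I,v}y_v(I)$. Rounding the weights loses at most $\theta/2$ in total, so
$$\sum_{I,v}p_{I,v}\big(\mathbf 1[v\in C_I]-y_v(I)\big)\ge\sum_{I,v}p_{I,v}\big(y_v^*(I)-y_v(I)\big)-\frac\theta2\ge-\frac\theta2 .$$

Repeat this with $p$ chosen by the multiplicative weights method [3], using the losses $\mathbf 1[v\in C_I]-y_v(I)\in[-1,1]$. After $O(\theta^{-2}\log(Kn))$ rounds the average regret is at most $\theta/2$. Hence every pair $(I,v)$ has average loss at least $-\theta$. The average of the vectors $y$ and the uniform distributions on the computed covers therefore satisfy (2).

Condition (2) can be checked. Among all guesses for which the procedure achieves it, keep one minimizing $\sum_j\omega_jt_ju_j$. This gives (3). ∎

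### 3.4 The key inequality

In the rounding below, phases alternate between *long* and *short*. The quantities $G_j$ and $H_j$ will bound the probability that a client is still uncovered after phase $j$, when that phase is long or short respectively.

**Lemma 7.** Let $0\le y_1\le\dots\le y_K\le1$, and let $y_j=0$ for $j\le0$. Put
$$q_j=1-y_j,\qquad e_j=\tfrac58y_{j-2}+\tfrac38y_{j-3},\qquad A=\tfrac{15}4,\qquad B=\tfrac{47}{12}.$$
Let $G_j=H_j=1$ for $j\le0$, and let
$$G_j=q_jH_{j-1},\qquad H_j=(q_j+e_j)G_{j-1}.$$
Then
$$\sum_{j=1}^K3^j(AG_j+BH_j)\le(A+B)\sum_{j=1}^K3^jq_j .$$

*Proof.* The recurrences also hold for $j\le0$. Since $e_j\le y_{j-2}\le y_j$, all $G_j$ and $H_j$ lie in $[0,1]$.

Write $H_j=q_jG_{j-1}+e_jq_{j-1}H_{j-2}$, and move the second term to summand $j-1$. As $e_1=0$, the left side is at most
$$\sum_{j=1}^K3^jq_j\Phi_j,\qquad\text{where}\quad\Phi_j=(A+3Be_{j+1})H_{j-1}+BG_{j-1}.$$
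It suffices to prove $\Phi_j\le A+B$.

We have $H_i=(q_i+e_i)q_{i-1}H_{i-2}$. The AM–GM inequality gives
$$H_i\le(1-y_i+y_{i-1})(1-y_{i-1})\le(1-y_i/2)^2 .$$
Applying this bound to $H_{i-2}$ and using AM–GM for three factors,
$$H_i\le q_{i-1}(1-y_i+y_{i-2})(1-y_{i-2}/2)^2\le q_{i-1}(1-y_i/3)^3 .$$
With $x=y_{j-1}$ and $w=y_{j-2}$, these two bounds give
$$\Phi_j\le\Big(A+\tfrac{235}{32}x+\tfrac{141}{32}w\Big)(1-w)(1-x/3)^3+B(1-x)(1-w/2)^2 .$$

Since $A=\frac{120}{32}$,
$$\Big(A+\tfrac{235}{32}x+\tfrac{141}{32}w\Big)(1-w)\le A+\tfrac{235}{32}x+\tfrac{21}{32}(1-x)w .$$
Also $(1-w/2)^2\le1-\frac34w$. Because $\frac{21}{32}\le\frac34B$, the terms containing $w$ have a nonpositive sum. Therefore
$$\Phi_j\le\Big(A+\tfrac{235}{32}x\Big)(1-x/3)^3+B(1-x).$$

Finally, $\frac{235}{32}\le\frac{23}3=A+B$ and $(1-x/3)^3\le \exp(-x)\le1/(1+x)$. Hence
$$\Phi_j\le\frac{A+(A+B)x}{1+x}+B(1-x)\le A+Bx+B(1-x)=A+B. \qquad∎$$

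### 3.5 Rounding one epoch

Let $N'_j\ge N_j$ be the number of clients missed by phases $1,\dots,j$ of this epoch. Put $\ell_{K+1}=t_{K+1}$. This is the true budget of the next phase, which is either the final phase or uses the window $(0,1)$ of the next epoch.

**Lemma 8.** In polynomial time one can choose, for each phase $j$, a window $(a_j,j)$ and a cover for it, such that with $\ell_j=\ell(a_j,j)$,
$$\sum_{j=1}^K(\ell_j+\ell_{j+1})N'_j\le\sum_{j=1}^K\omega_jt_jU(t_j)+4nK\theta\sum_{j=1}^Kt_j .$$

*Proof.* Start from Lemma 6. Choose a parity uniformly at random. Call an index $j\in\{1,\dots,K+1\}$ *short* if it has this parity, and *long* otherwise.

- For long $j$, set $b_j=-\infty$, with the convention $t_{-\infty}=0$.
- For short $j$, independently set $b_j=j-2$ with probability $5/8$ and $b_j=j-3$ with probability $3/8$.

Let $a_j=b_j$ if $b_j\ge1$ and $j<K$, and let $a_j=0$ otherwise. For $j\le K$, sample a cover for $(a_j,j)$ from its distribution, independently.

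We show that the bound holds in expectation. The experiment has polynomially many outcomes, so the best one can be found by enumeration.

Fix a client $v$ and use the notation of Lemma 7 with $y_j=y_{v,j}$ and $y_{-\infty}=0$. Define
$$\tilde\ell_j=t_j-t_{b_j},\qquad M_j=\prod_{h=1}^j(q_h+y_{b_h}).$$
All factors lie in $[0,1]$, and $y_{a_h}\le y_{b_h}$. So by (2), conditioned on the $b_h$, phases $1,\dots,j$ miss $v$ with probability at most $M_j+K\theta$. Since $\ell_j+\ell_{j+1}\le4t_j$, the terms $K\theta$ account for the last sum in the lemma. By (3), it remains to prove
$$\mathbb E\sum_{j=1}^K(\ell_j+\ell_{j+1})M_j\le\sum_{j=1}^K\omega_jt_jq_j. \tag{4}$$

*Main term.* Condition on the parity. Then $\mathbb EM_j=G_j$ if $j$ is long, and $\mathbb EM_j=H_j$ if $j$ is short. For short $j$,
$$\mathbb E\tilde\ell_j=\big(1-\tfrac58\cdot\tfrac19-\tfrac38\cdot\tfrac1{27}\big)t_j=\tfrac{11}{12}t_j .$$

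If $j$ is long, then $\tilde\ell_{j+1}$ is independent of $M_j$, so
$$\mathbb E[(\tilde\ell_j+\tilde\ell_{j+1})M_j]=\big(1+\tfrac{11}4\big)t_jG_j=At_jG_j .$$

If $j$ is short, then $\tilde\ell_j$ is decreasing in $b_j$, while $q_j+y_{b_j}$ is nondecreasing in $b_j$. Their covariance is therefore nonpositive. Moreover $b_j$ is independent of $M_{j-1}$, so
$$\mathbb E[(\tilde\ell_j+\tilde\ell_{j+1})M_j]\le\big(\tfrac{11}{12}+3\big)t_jH_j=Bt_jH_j .$$

Each index is long with probability $1/2$, and $(A+B)/2=23/6$. Lemma 7 gives
$$\mathbb E\sum_{j=1}^K(\tilde\ell_j+\tilde\ell_{j+1})M_j\le\frac{23}6\sum_{j=1}^Kt_jq_j .$$

*Boundary terms.* We always have $\ell_j\le\tilde\ell_j+t_j/9$, and $\ell_j=\tilde\ell_j$ unless $j\in\{1,2,3,K,K+1\}$. So replacing $\tilde\ell$ by $\ell$ affects only the summands $j\in\{1,2,3,K-1,K\}$, each by at most $\frac49t_jM_j$.

Now $M_1=q_1$. For $j\ge2$ we have $M_j\le q_{j-1}$, because one of $j-1$ and $j$ is long. The total increase is thus at most
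$$\tfrac49\big(4t_1q_1+3t_2q_2+3t_{K-2}q_{K-2}+3t_{K-1}q_{K-1}\big).$$
This is covered by the extra 2 in $\omega_1,\omega_2,\omega_{K-2},\omega_{K-1}$, which proves (4). ∎

### 3.6 Summing the epochs

Return to global phase numbers, and extend $\omega_j$ with period $K$. By (1),
$$n\ell_1\le\delta D,\qquad 4nK\theta\sum_{j=1}^Jt_j\le6nK\theta t_J\le\delta D .$$
Lemmas 5 and 8 therefore give routes of total latency at most
$$(1+\delta)\big(2\delta\,\mathrm{OPT}+\Psi(\tau)\big),\qquad\text{where}\quad\Psi(\tau)=\sum_{j\ge1}\omega_j\,3^j\tau\,U(3^j\tau).$$

Let $\tau'=3^u\tau_0$ with $u$ uniform in $[0,K)$. For each residue $h$ modulo $K$,
$$\mathbb E\sum_{j\equiv h}3^j\tau'\,U(3^j\tau')\le\frac1K\int_{-\infty}^\infty3^x\tau_0\,U(3^x\tau_0)\,dx=\frac{\mathrm{OPT}}{K\ln3}.$$
Since $\sum_{h=1}^K\omega_h=23K/6+8$, some $\tau'$ satisfies $\Psi(\tau')\le(23/6+8\delta)\,\mathrm{OPT}/\ln3$.

Round $\tau'$ up to a multiple $\tau$ of $\delta\tau_0$. The algorithm tries this $\tau$. Because $U$ is nonincreasing, $\Psi(\tau)\le(1+\delta)\Psi(\tau')$. The approximation ratio is therefore at most
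$$(1+\delta)\Big(2\delta+(1+\delta)\frac{23/6+8\delta}{\ln3}\Big),$$
which tends to $23/(6\ln3)$ as $K\to\infty$. This proves Theorem 1 for $k=1$, and for every fixed $k$ once Lemma 4 is proved.

## 4. Heavy and light regions

### 4.1 A common statement

Let $(W,c)$ be a metric on $N$ points. A *request* $(s,s',i)$ asks vehicle $i$ to connect $s$ and $s'$. A *solution* for a list of requests consists of edge multisets $F_1,\dots,F_k$ such that:

1. the two ends of each request of vehicle $i$ are connected in $F_i$;
2. every edge of $F_i$ is connected in $F_i$ to an end of a request of vehicle $i$.

A solution *covers* the ends of the requests and the ends of its edges. A *reference routing* consists of one $s$–$s'$ walk with at most $N$ edges for each request. Any walk can be shortcut to this size without changing its ends or its point set.

We treat two modes together.

- **Tree mode.** The weights $\pi$ are arbitrary nonnegative integers, and $\rho=1+\eta$.
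- **Tour mode.** Here $\pi\equiv1$, reference routings must visit all of $W$, and $\rho=\alpha$, where we may assume $\alpha\le2$. Solutions must also satisfy a parity condition: adding an edge $ss'$ to $F_i$ for each request $(s,s',i)$ makes all degrees even.

**Proposition 9.** Fix $k$, $m$ and $0<\eta\le1/2$. Suppose the distances and weights are integers given in unary, and there are at most $m$ requests. In polynomial time one can compute a list of solutions with the following property. Take any reference routing, let $\lambda_i$ be the length it assigns to vehicle $i$, and let $\Lambda=\sum_i\lambda_i$. Then some listed solution covers at least as much weight and satisfies
$$c(F_i)\le\rho\lambda_i+23\eta\Lambda\quad\text{for all }i.$$

For the analysis, fix a reference routing. The *trace* of $X\subseteq W$ is the list of maximal subwalks of the reference walks that lie in $X$, including one-point subwalks. We use the following notation.

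- $R(X)$ is the list of requests defined by the trace, $m(X)$ is their number, and $Z(X)$ is the set of their ends.
- $\lambda_i(X)$ is the length of vehicle $i$ in the trace, and $\Lambda(X)=\sum_i\lambda_i(X)$.
- $X^\circ$ is the set of visited points of $X$.
- $Y(X)$ is $Z(X)$ together with a farthest pair of points of $X^\circ$.

Write $\operatorname{mst}$ for the cost of a minimum spanning tree. Call $X$ **light** if $X^\circ=\emptyset$ or $\operatorname{mst}(Y(X))\le\eta^2\Lambda(X)$, and **heavy** otherwise.

### 4.2 Solving one region

**Lemma 10.** Given $X$, $R(X)$ and the numbers $\lambda_i(X)$, one can compute in polynomial time a solution for $R(X)$ inside $X$ that covers weight at least $\pi(X^\circ)$ and has $c(F_i)\le5\Lambda(X)$ for all $i$. If $X$ is light, one can instead achieve
$$c(F_i)\le\rho\lambda_i(X)+18\eta\Lambda(X).$$

*Proof.* We omit the argument $X$. If there are no requests, return the empty solution.

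*First bound.* Contract $Z$ to a single point and take shortest-path distances. The trace becomes a walk from that point of length at most $\Lambda$. Apply Corollary 3 and undo the contraction. This gives an edge set of cost at most $2\Lambda$ in which every component meets $Z$. Together with $Z$, it covers weight at least $\pi(X^\circ)$.

Double each component and give it to a vehicle that has a request end in it. Add the direct edge of every request, at total cost at most $\Lambda$. The result is a solution in either mode, of total cost at most $5\Lambda$.

*Second bound.* Let $X$ be light. By the first bound, we may assume $\Lambda>0$. Pick $z\in Z$ and let $X'$ be the set of points of $X$ within distance $\eta^2\Lambda$ of $z$. Then $X'\supseteq X^\circ$, and $X'$ has diameter at most $2\eta^2\Lambda$.

Add a minimum spanning tree of $Y$ to the trace. All odd-degree points lie in $Y$, so a second copy of a subset of this tree corrects the parities. Thus a closed walk of length at most $(1+2\eta^2)\Lambda$ visits $X^\circ$.

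We can therefore compute a tree $T$ in $X'$ with
$$\pi(T)\ge\pi(X^\circ),\qquad c(T)\le\rho(1+2\eta^2)\Lambda\le3\Lambda .$$
In tree mode, use Corollary 3. In tour mode $X=X^\circ$, and $T$ is the path obtained by deleting an edge from an $\alpha$-approximate tour of $X$.

Put $h=2\eta\Lambda$. Every edge of $T$ costs at most $h$. Root $T$ and repeatedly take a lowest vertex whose subtree costs at least $h$. Each branch below it costs less than $2h$, so we can cut off some of these branches with total cost in $[h,3h)$. With the remainder, this divides $T$ into at most $c(T)/h+1\le2/\eta$ connected pieces, each of cost less than $3h$.

Assign the pieces one at a time, always to a vehicle with $\lambda_i>0$ whose current load is at most $c(T)\lambda_i/\Lambda$. Such a vehicle exists because these thresholds sum to $c(T)$. A vehicle without requests receives nothing. Every other vehicle $i$ receives the following.

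- Its pieces, of total cost at most $c(T)\lambda_i/\Lambda+3h\le\rho\lambda_i+8\eta\Lambda$.
- At most two edges per piece, joining the piece to one of its request ends. In tour mode the piece is a path, and the two edges close it into a cycle. These edges cost at most $(2/\eta)\cdot4\eta^2\Lambda=8\eta\Lambda$.
- Its own copy of a minimum spanning tree of $Z$, and in tour mode a second copy of the subset that corrects its parities. Since $\operatorname{mst}(Z)\le2\operatorname{mst}(Y)$, this costs at most $4\eta^2\Lambda\le2\eta\Lambda$.

This is a solution with the required cost. ∎

### 4.3 Heavy regions can be split

**Lemma 11.** There is a constant $Q=Q(m,\eta)$ and a rooted binary tree of subsets of $W$ such that:

1. the root is $W$, and each inner node is the disjoint union of its two nonempty children;
2. each node $X$ is a Boolean combination of at most $Q$ balls and has $m(X)\le Q$;
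3. the sum of $\Lambda(X)$ over the heavy leaves is at most $\eta\Lambda(W)$.

*Proof.* Let $X$ be heavy and write $Y=Y(X)$, so $|Y|\le2m(X)+2$. For $r\ge0$, join two points of $Y$ if their distance is at most $2r$. Let $\kappa(r)$ be the number of components of this graph. When $\kappa(r)\ge2$, each component $C$ defines an *$r$-moat*: the set of points of $X$ within distance $r$ of $C$.

For fixed $r$ the moats are disjoint, and they grow and merge as $r$ increases. So all moats together form a laminar family. Each moat contains a point of $Y$ and misses another. Let the *width* $w(S)$ be the measure of the set of $r$ for which $S$ is an $r$-moat. Kruskal's algorithm shows that
$$\sum_Sw(S)\ge\int_0^\infty(\kappa(r)-1)\,dr=\tfrac12\operatorname{mst}(Y)>\tfrac12\eta^2\Lambda(X). \tag{5}$$

Moreover, for all $x,x'\in X$,
$$\sum_{S\text{ separating }x,x'}w(S)\le c(x,x'). \tag{6}$$
To see this, let $d,d'$ be the distances from $x,x'$ to $Y$, and put $r^*=(d+d'+c(x,x'))/2\ge\max(d,d')$. No $r$-moat separates $x$ from $x'$ when $r\ge r^*$, and none contains $x$ when $r<d$. So the moats containing $x$ but not $x'$ have total width at most $r^*-d$. Symmetrically, the others have total width at most $r^*-d'$. These bounds sum to $c(x,x')$.

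We split $X$ in one of two ways.

*Type 1: some moat $S$ is crossed by no edge of the trace.* Split $X$ into $S$ and $X\setminus S$. Both contain visited points, so both have fewer than $m(X)$ requests.

*Type 2: every moat is crossed.* Call a moat *good* if the trace crosses it at most $4/\eta^2$ times. By (6), the other moats have total width at most $\eta^2\Lambda(X)/4$. By (5), the good moats have total width at least $\eta^2\Lambda(X)/4$. Each of them is crossed, so by (6) the trace edges that cross good moats have total length at least $\eta^2\Lambda(X)/4$.

Split along all good moats as follows. Starting with $S=X$, peel off the maximal good moats properly contained in $S$ one at a time, omitting any split with an empty side. Then treat each of these moats in the same way.

Disjoint moats contain disjoint subsets of $Y$. So every set that arises is $X$ or a good moat, minus at most $|Y|$ disjoint good moats. It is a Boolean combination of $X$ and at most $2|Y|$ balls, and it has at most $m(X)+4(|Y|+1)/\eta^2$ requests. No final part contains an edge that crosses a good moat. Hence the final parts have total trace length at most $(1-\eta^2/4)\Lambda(X)$.

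One *round* processes every current heavy leaf $X$. It applies type 1 splits to heavy parts for as long as possible, which takes depth less than $m(X)$. It then applies one type 2 split to each remaining heavy part.

A round multiplies the total trace length of the heavy leaves by at most $1-\eta^2/4$. So $\lceil4\eta^{-2}\ln(1/\eta)\rceil$ rounds give property 3. In each round, the numbers of balls and requests per set are bounded by a function of $\eta$ and of their values before the round. This gives property 2. ∎

### 4.4 Proof of Proposition 9

There are at most $N^2$ distinct balls. Hence the family $\mathcal F$ of Boolean combinations of at most $Q$ balls has polynomial size.

We run a dynamic program. A state consists of a set $X\in\mathcal F$, a list $R$ of at most $Q$ requests with ends in $X$, and an integer cost vector in $[0,14mN\max c]^k$. It stores the heaviest solution found for $R$ inside $X$ with this cost vector. We process the sets by increasing size and generate candidates in two ways.

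*Direct candidates.* Run both routines of Lemma 10 on $(X,R)$ for every integer vector $(\lambda_i)\in[0,mN\max c]^k$. Keep the outputs that are solutions.

*Combined candidates.* Try every partition of $X$ into nonempty sets $X_1,X_2\in\mathcal F$. Try every way of replacing each request $(s,s',i)$ by a sequence
$$(s_1,s_1',i),\dots,(s_p,s_p',i),\qquad s_1=s,\quad s_p'=s',$$
such that each new request lies within $X_1$ or within $X_2$, and each side receives at most $Q$ requests. Take any stored solutions for the two sides, and give vehicle $i$ the linking edges $s'_gs_{g+1}$ for $1\le g<p$.

The links chain the new requests together, so both connectivity conditions hold for $R$. The parity condition is preserved because the new request edges, the links and $ss'$ form a closed walk. The covered weights add because $X_1$ and $X_2$ are disjoint.

All of this takes polynomial time. We output the solutions stored for $W$ and the input requests.

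Now take the tree of Lemma 11. Give a light leaf $X$ the error $18\eta\Lambda(X)$, give a heavy leaf the error $5\Lambda(X)$, and give an inner node the sum of the errors of its children. We claim that for every node $X$, a stored solution for $(X,R(X))$ covers weight at least $\pi(X^\circ)$ and costs vehicle $i$ at most $\rho\lambda_i(X)$ plus the error of $X$.

At leaves this is Lemma 10. At an inner node, combine the solutions of the two children, using as links the trace edges that run between them. The links of vehicle $i$ cost exactly $\lambda_i(X)-\lambda_i(X_1)-\lambda_i(X_2)$, so the claim follows by induction.

The error at the root is at most $18\eta\Lambda+5\eta\Lambda=23\eta\Lambda$. In particular, all costs in this induction are at most $14\Lambda$, so they lie within the table. ∎

### 4.5 Proofs of Lemma 4 and Theorem 2

We may assume $\delta\le1$. Suppose a reference routing has at most three requests per vehicle, and each vehicle has length at most $L$. Put $u=\eta L/(3N)$ and
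$$c'(x,x')=\min\big\{\lceil c(x,x')/u\rceil,\ \lceil4L/u\rceil\big\}.$$
This is a metric with polynomially bounded integer values. Each vehicle has $c'$-length at most $L/u+3N=(1+\eta)L/u$.

Proposition 9 gives a solution that covers at least as much weight as the reference routing and has
$$c'(F_i)\le(\rho+23k\eta)(1+\eta)L/u .$$
For small enough $\eta$, this is at most $(1+\delta)L/u$ in tree mode and at most $(\alpha+\delta)L/u$ in tour mode. Both values are below $4L/u$, so no edge of truncated length is used. Hence $c(F_i)\le u\,c'(F_i)$, which is at most $(1+\delta)L$ or $(\alpha+\delta)L$ respectively.

**Proof of Lemma 4.** Take admissible walks of maximum weight, and cut $P_i$ at $z_i$ and $z_i'$ into three consecutive walks. Enumerate the polynomially many possibilities for the resulting $3k$ requests, and run tree mode on each. Return the heaviest solution in which each vehicle costs at most $(1+\delta)L$. The three requests of a vehicle form a chain, so $F_i$ is connected and contains $z_i$ and $z_i'$. Take a spanning tree of it. This proves Lemma 4 and completes the proof of Theorem 1. ∎

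**Proof of Theorem 2.** Instances with optimum zero are trivial. Otherwise, if $g$ is the length of the longest edge in a shortcut optimal solution, then $g\le\mathrm{OPT}\le Ng$. So by trying polynomially many values we may assume $\mathrm{OPT}\le L\le(1+\delta)\mathrm{OPT}$.

Run tour mode with one request per vehicle. The solution covers every point. By the connectivity and parity conditions, each $F_i$ is an Euler walk between the prescribed ends of vehicle $i$. Its length is at most $(\alpha+\delta)(1+\delta)\mathrm{OPT}$. Taking $\delta$ small proves the theorem. ∎

## References

1. A. Archer, A. Blasiak. Improved approximation algorithms for the minimum latency problem via prize-collecting strolls. SODA 2010.
2. A. Archer, A. Levin, D. P. Williamson. A faster, better approximation algorithm for the minimum latency problem. *SIAM J. Comput.* 37, 2008.
3. S. Arora, E. Hazan, S. Kale. The multiplicative weights update method: a meta-algorithm and applications. *Theory of Computing* 8, 2012.
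4. A. Blum, P. Chalasani, D. Coppersmith, W. Pulleyblank, P. Raghavan, M. Sudan. The minimum latency problem. STOC 1994.
5. K. Chaudhuri, B. Godfrey, S. Rao, K. Talwar. Paths, trees, and minimum latency tours. FOCS 2003.
6. C. Chekuri, N. Korula, M. Pál. Improved algorithms for orienteering and related problems. *ACM Trans. Algorithms* 8, 2012.
7. M. Deppert, M. Kaul, M. Mnich. A (3/2+ε)-approximation for multiple TSP with a variable number of depots. arXiv:2307.07180, 2023.
8. G. N. Frederickson, M. S. Hecht, C. E. Kim. Approximation algorithms for some routing problems. *SIAM J. Comput.* 7, 1978.
9. M. Goemans, J. Kleinberg. An improved approximation ratio for the minimum latency problem. *Math. Programming* 82, 1998.
10. S. M. Griesbach, F. Hommelsheim, M. Klimm. Approximation algorithms for discounted graph search with norm objectives. arXiv:2607.11301, 2026.
11. A. R. Karlin, N. Klein, S. Oveis Gharan. A deterministic better-than-3/2 approximation algorithm for metric TSP. IPCO 2023.
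12. H. Li. Reducing prize-collecting stroll and related routing problems to prize-collecting TSP. arXiv:2606.18157, 2026.
13. I. Post, C. Swamy. Linear programming-based approximation algorithms for multi-vehicle minimum latency problems. SODA 2015.
14. R. Sitters. Polynomial time approximation schemes for the traveling repairman and other minimum latency problems. *SIAM J. Comput.* 50, 2021.
15. V. Traub, J. Vygen. *Approximation Algorithms for Traveling Salesman Problems*, Chapter 16. Cambridge University Press, 2025.
16. V. Traub, J. Vygen, R. Zenklusen. Reducing path TSP to TSP. STOC 2020.
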